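\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cM{\mathcal M}
\newcommand\fa{\mathfrak a}
\newcommand\fq{\mathfrak q}
\newcommand\one{\mathbf 1}
\newcommand\Tlc{\mathcal T^{\mathrm{lc}}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Classification of threefold log canonical thresholds}
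\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the set $\Tlc_{3,\mathrm{sm}}$ of log canonical thresholds of hypersurfaces in smooth threefolds. Each of them is the threshold of a polynomial with at most three terms, which answers a question of Koll\'ar in dimension three. We also determine the set $\Tlc_3$ of all threefold log canonical thresholds. The additional values come from weighted homogeneous compound Du Val points. For both sets, membership of a given fraction is decided by an explicit finite test.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\bC$ throughout.

Let $X$ be a log canonical (lc) variety and $S$ a nonzero effective $\bQ$-Cartier integral divisor on $X$. Their log canonical threshold is
$$\lct(X,S)=\sup\{t\mid (X,tS)\text{ is lc}\}.$$
Write $\Tlc_n$ for the set of positive thresholds with $\dim X=n$, and $\Tlc_{n,\mathrm{sm}}$ for the subset obtained from smooth $X$. Apart from the value $0$, the latter is the set $\mathcal{HT}_n$ of complex singularity exponents of holomorphic functions in $n$ variables \cite{Kol08}. This paper determines both sets for $n=3$.

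These sets satisfy the ascending chain condition in every dimension \cite{dFEM,HMX}, but much less is known about their elements. Kuwata computed $\mathcal{HT}_2$ \cite{Kuw99a}. In dimension three, Koll\'ar showed that the largest threshold below $1$ is $\frac{41}{42}$ \cite{Kol94}, Kuwata listed $\mathcal{HT}_3\cap[\frac56,1]$ \cite{Kuw99b}, and Prokhorov found the accumulation points of $\Tlc_3$ in $[\frac12,1]$ \cite{Pro01,Pro02}. To our knowledge, neither $\mathcal{HT}_3$ nor $\Tlc_3$ has been described in full.

Newton polyhedra give a large subset of $\mathcal{HT}_n$, and Koll\'ar raised the possibility that they give all of it \cite[(15.4)]{Kol08}. For $n=2$ this follows from Varchenko's theorem that the Newton polygon computes the threshold in suitable coordinates. For $n=3$ such coordinates need not exist; see \cite[6.40 and 6.45]{KSC}. We show that the answer for $n=3$ is nevertheless positive. The question for $n\ge4$ is not treated here.

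To state the results, put $\one=(1,\dots,1)$. For $w\in\bZ_{\ge0}^n$, let $|w|=\sum w_i$ and let $\Pi_k(w)$ be the convex hull of the exponents of the monomials of $w$-degree $k$. Define
$$\cM=\left\{\sum_{i,j}(M^{-1})_{ij}\ \Bigg|\ \begin{array}{l}M\text{ is an invertible matrix of size at most $3$ with entries in }\bZ_{\ge0},\\ \text{and all row sums and column sums of $M^{-1}$ are nonnegative}\end{array}\right\}.$$

\begin{thm}[= Theorem \ref{smooth}]\label{introsm}
Let $c=p/q$ be a positive fraction in lowest terms. The following are equivalent.
\begin{enumerate}
\item $c$ is the log canonical threshold of an ideal on a smooth threefold.
\item $\one\in c\,\Pi_q(w)$ for some $w\in\bZ_{\ge0}^3$ with $|w|=p$.
\item $c\in\cM$.
\end{enumerate}
In particular, $\Tlc_{3,\mathrm{sm}}=\cM\cap(0,1]$.
\end{thm}

\begin{thm}[= Theorem \ref{all}]\label{introall}
A fraction $c=p/q\in(0,1]$ in lowest terms lies in $\Tlc_3$ if and only if either $c\in\cM$, or there are $w\in\bZ_{>0}^4$ and a positive integer $d\le30q$ such that
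$$|w|=p+d,\qquad \one\in\Pi_d(w)+c\,\Pi_q(w),$$
and the general polynomial of $w$-degree $d$ has an isolated singularity.
\end{thm}

For a given fraction, each theorem leaves only finitely many weights to inspect. The two sets differ: for instance, $\frac{10}{11}\in\Tlc_3\setminus\Tlc_{3,\mathrm{sm}}$ (Remark \ref{example}).

Here is an outline of the proof of Theorem \ref{introsm}. The threshold is computed by a Koll\'ar component, and it survives the degeneration of the germ to the spectrum of the associated graded ring $R$ \cite{Xu14,LX20}. Koll\'ar components over smooth and toric threefold points were studied by Kudryavtsev \cite{Kud}. They can be complicated: for example, $\Spec R$ can be a cone over any of the infinitely many special degenerations of $\bP^2$ in \cite[\S6]{LXZ}. We do not use a classification of them. Instead we prove that there is always a dominant morphism $\bC^3\to\Spec R$ that respects the gradings and the volume forms (Proposition \ref{cover}). This turns the threshold into a monomial one.

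To build the morphism, we show that $\Spec R$ is either $\bC^3$ or birationally a family of affine lines over a Du Val surface. The obstruction lies in finitely many degenerate fibres. We bound their weights from below, and then replace each of them by an auxiliary integral weight obtained by rounding. Floor and ceiling estimates for auxiliary weights were used by Chen, Chen and Wu \cite{CCW} to reduce \emph{canonical} thresholds of singular threefolds to the smooth case. We also use MacLane's successive approximation of valuations \cite{Mac}, and a locally nilpotent derivation induced by a Jacobian, as in the study of polynomial automorphisms \cite{LV}.

For Theorem \ref{introall} we use cyclic covers and terminalizations, which are standard tools for threefold thresholds \cite[\S5]{Kol94}. The point is to terminalize after the degeneration. This produces a weighted homogeneous compound Du Val (cDV) point whose grading computes the threshold. We then bound its degree, treating type $cA$ and types $cD$, $cE$ separately.

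\section{Classification of $\Tlc_{3,\mathrm{sm}}$}

We start with some conventions and two lemmas that are also needed in Section 3.

A nonzero rational top form $\omega$ assigns the log discrepancy $\ord_E\omega+1$ to a divisorial valuation $\ord_E$. We extend this homogeneously to multiples of $\ord_E$, and it is then unchanged under finite field extensions. For $\omega=\dlog f_1\wedge\dots\wedge\dlog f_n$ it is nonnegative, and it vanishes on valuations that are monomial in the $f_i$.

Let $I_k(w)$ be the ideal generated by the monomials of $w$-degree $k$. By Howald's theorem \cite{How}, a product $\prod\fa_j^{c_j}$ of monomial ideals is lc if and only if $\one\in\sum c_j\mathrm{Newt}(\fa_j)$. Suppose that $\fa_j$ is generated by monomials of $w$-degree $k_j$, and that $|w|=\sum c_jk_j$. Then only points of degree $k_j$ in $\mathrm{Newt}(\fa_j)$ can contribute. In particular, under this condition on $|w|$,
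\begin{equation}\label{howald}
\Bigl(\bC^n,\prod I_{k_j}(w)^{c_j}\Bigr)\text{ is lc}\iff\one\in\sum c_j\Pi_{k_j}(w).
\end{equation}

Let $c>0$. A \emph{$c$-cone} is a finitely generated normal graded domain $R=\bigoplus_{k\ge0}R_k$ with $R_0=\bC$ such that:
\begin{itemize}
\item $\Spec R$ has canonical singularities, and its canonical module is generated by a homogeneous form $\omega_0$ of degree $A>0$;
\item $m=A/c$ is an integer and $(\Spec R,(R_m)^c)$ is lc.
\end{itemize}

A \emph{Koll\'ar component} over a klt point $o\in X$ is a prime divisor $E$ that is the fibre over $o$ of a birational morphism $Y\to X$, an isomorphism elsewhere, with $(Y,E)$ plt and $-E$ relatively ample. We use two facts about them. First, the threshold of an $\mathfrak m_o$-primary ideal is computed by a Koll\'ar component (\cite[Lemma 1]{Xu14}, \cite[Proposition 2.10]{LX20}). Second, for $v=\ord_E$ the extended Rees algebra of $v$ is finitely generated, and $\Spec\gr_v\cO_{X,o}$ is klt \cite[\S2.4]{LX20}. We write $\bar f$ for the initial form of $f$ with respect to $v$.

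\begin{lem}\label{degen}
Let $o\in X$ be a Gorenstein canonical point of dimension $n$, and let $\omega$ generate its canonical module. Let $v$ be given by a Koll\'ar component of log discrepancy $A$, and put $R=\gr_v\cO_{X,o}$.
\begin{enumerate}
\item The canonical module of $R$ has a generator $\omega_0$ of degree $A$ with the following property. If $df_1\wedge\dots\wedge df_n=J\omega$, then $v(J)\ge\sum v(f_i)-A$ and $d\bar f_1\wedge\dots\wedge d\bar f_n=[J]\omega_0$, where $[J]$ is the class of $J$ in degree $\sum v(f_i)-A$.
\item If $(X,\fa^c)$ is lc and $\{o\}$ is an lc centre, then $v$ can be chosen so that $R$ is a $c$-cone.
\end{enumerate}
\end{lem}

\begin{proof}
Take $X$ affine and put $\mathcal X=\Spec\bigoplus_{k\in\bZ}\{f\mid v(f)\ge k\}s^{-k}$. This normal variety maps birationally to $X\times\bC$, and its divisor $s=0$ is $\Spec R$. The order along this divisor is the Gauss extension of $v$ with $s\mapsto1$, which has log discrepancy $A+1$ over $X\times\bC$. Hence $s^{-A}\omega\wedge\dlog s$ trivializes $K_{\mathcal X}+\Spec R$. Let $\omega_0$ be its residue. The functions $F_i=s^{-v(f_i)}f_i$ restrict to $\bar f_i$, and
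$$dF_1\wedge\dots\wedge dF_n\wedge\dlog s=s^{A-\sum v(f_i)}J\cdot s^{-A}\omega\wedge\dlog s.$$
This proves (1).

For (2), replace $\fa$ by $\fa+\mathfrak m_o^N$ with $N\gg0$, which preserves the hypotheses. Choose $v$ with $A=cm$, where $m=v(\fa)$. Then $(\mathcal X,\Spec R+(s^{-m}\fa)^c)$ is the crepant pullback of the lc pair $(X\times\bC,X\times\{0\}+\fa^c)$. The restriction of $s^{-m}\fa$ to $\Spec R$ lies in the ideal $(R_m)$, so (2) follows by adjunction.
\end{proof}

For a polynomial $f$, let $\Pi(f)$ be the convex hull of the exponents of its terms.

\begin{lem}\label{terminal}
Let $R$ be a $c$-cone of dimension $n\le3$, with $c=p/q$ in lowest terms. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\one\in c\,\Pi_q(w)$ for some $w\in\bZ^3_{\ge0}$ with $|w|=p$.
\item[(b)] There is a singular isolated cDV point $f=0$, homogeneous of degree $d$ for weights $w\in\bZ_{>0}^4$ with $|w|=p+d$, such that $\one\in\Pi(f)+c\,\Pi_q(w)$ in every homogeneous coordinate system.
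\end{enumerate}
If $n\le2$, or if $R$ is a polynomial ring, then \textup{(a)} holds.
\end{lem}

\begin{proof}
Rescale the grading so that $\bC^*$ acts faithfully, and put $e=\gcd(A,m)$. The subgroup $\mu_e\subset\bC^*$ preserves $\omega_0$, so it acts freely in codimension one. Thus $\bigoplus_kR_{ek}$ is again a $c$-cone, and we may assume that $A=p$ and $m=q$.

Let $W\to\Spec R$ be a crepant terminalization, obtained by running the minimal model program on an equivariant resolution. It is equivariant because $\bC^*$ is connected. If $n\le2$, then $W$ is smooth. If the original ring was a polynomial ring, then $\Spec R$ is a Gorenstein toric variety of dimension at most three, and we take for $W$ a toric crepant resolution. In general, $W$ has only isolated cDV points \cite[Corollary 5.38]{KM}. The form $\omega_0$ trivializes $K_W$, and $(W,(R_q)^c)$ is lc.

Let $o'$ be a general point of the centre on $W$ of the valuation defined by the grading. Let $\Spec R'$ be an invariant affine neighbourhood of $o'$. Then $R'$ is nonnegatively graded, and the centre is cut out by $R'_{>0}$.

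If $W$ is smooth at $o'$, choose homogeneous local parameters, of degrees $w_i\ge0$. We have $|w|=\deg\omega_0=p$, and $R_q\subset I_q(w)$ near $o'$. Now \eqref{howald} gives (a), after adding zero weights if $n<3$.

Otherwise the centre is a point. So $R'_0=\bC$ and $R'=\bC[x_1,\dots,x_4]/(f)$, with positive weights and $|w|-d=p$. By inversion of adjunction \cite{Kaw}, the pair $(\bC^4,(f)\cdot I_q(w)^c)$ is lc at the origin. Enlarging $(f)$ to the ideal generated by its terms and applying Howald's theorem gives (b).
\end{proof}

The next proposition is the main step.

\begin{prop}\label{cover}
Let $v$ be given by a Koll\'ar component over a smooth threefold point, and let $R$ and $\omega_0$ be as in Lemma \ref{degen}. There is a graded inclusion $R\subset\bC[s_1,s_2,s_3]$, where the $s_i$ have positive rational degrees, such that $\omega_0=ds_1\wedge ds_2\wedge ds_3$.
\end{prop}

\begin{proof}
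\textbf{Step 1: the leading forms of the coordinates.}
Let $\cO$ be the local ring. For regular parameters $x_1,x_2,x_3$, put $w_i=v(x_i)$. Lemma \ref{degen} gives $|w|\le A$. Choose the parameters so that $|w|$ is maximal and $w_1\le w_2\le w_3$. Take $\omega=dx_1\wedge dx_2\wedge dx_3$; this changes $\omega_0$ only by a scalar.

We also write $w$ for the monomial valuation with these weights, so that $w\le v$ on $\cO$. Consider the map
$$\Lambda=\gr_w\cO=\bC[X_1,X_2,X_3]\longrightarrow R,\qquad X_i\mapsto\bar x_i,$$
and let $B$ be its image. We denote the image of $\psi\in\Lambda$ by $\bar\psi$. We have $v(f)>w(f)$ exactly when $\ini_wf$ lies in the kernel. If the kernel is zero, then $R=\Lambda$ and we are done. So assume that it is nonzero.

\begin{claim}\label{B}
The kernel is generated by an irreducible polynomial $\varphi$ that involves $X_3$. Put $d=\deg\varphi$ and $a=|w|-d$. Then $d>w_3$ and $d\ge2a$. Moreover, $R_k=B_k$ for $k\le d$, and $B$ is normal.
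\end{claim}

\begin{proof}[Proof of the Claim]
No homogeneous element of the kernel has a linear term, since using it as a parameter would increase $|w|$.

Suppose that $\bar x_1$ and $\bar x_2$ are algebraically dependent. Then $\bar x_2^{\,i}\in\bC^*\bar x_1^{\,j}$, where $w_1=ig$, $w_2=jg$ and $\gcd(i,j)=1$. Some Laurent monomial $t$ in $\bar x_1,\bar x_2$ has degree $g$ and satisfies $t^i\in\bC^*\bar x_1$. As $R$ is normal, $t\in R$. Hence $g\ge w_1$ and $i=1$, so the relation has a linear term, a contradiction.

The kernel is therefore a principal prime ideal $(\varphi)$, and $\varphi$ involves $X_3$. Thus $d\ge w_1+w_3$. Also $d\ge2w_2$, since otherwise every term of $\varphi$ would be divisible by $X_1$. It follows that $a\le w_2\le d/2$.

If $v(f)>w(f)$, then $w(f)\ge d$. So $v(f)\le d$ implies $\bar f\in B$, which gives $R_k=B_k$ for $k\le d$.

The normalization $\widetilde B\subset R$ is Cohen--Macaulay of dimension two. It therefore has a minimal resolution
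$$0\to\bigoplus_{j=1}^n\Lambda(-b_j)\to\bigoplus_{i=1}^n\Lambda(-a_i)\to\widetilde B\to0,$$
whose determinant is $\varphi$ up to a scalar. Order the degrees so that $0=a_1\le\dots\le a_n$ and $b_1\le\dots\le b_n$. If $b_i\le a_{i+1}$ for some $i<n$, the matrix is block triangular and $\varphi$ factors. Hence $b_i>a_{i+1}$ for $i<n$, and also $b_n>a_n$. Thus $d=\sum(b_i-a_i)>a_n$. All generators of $\widetilde B$ then lie in $B$.
\end{proof}

Put $\varphi_3=\partial\varphi/\partial X_3$. The form $\omega_B=d\bar x_1\wedge d\bar x_2/\bar\varphi_3$ generates the canonical module of $B$ and has degree $a$.

\medskip\noindent
\textbf{Step 2: a ruling of $\Spec R$.}
Put $\partial=\partial/\partial x_3$. By Lemma \ref{degen}, $\partial$ lowers $v$ by at most $A-w_1-w_2$. It induces a derivation $D$ of $R$, of degree $-(A-w_1-w_2)<0$, with
$$d\bar x_1\wedge d\bar x_2\wedge dh=D(h)\,\omega_0.$$
So $D$ is nonzero, locally nilpotent, and zero on $B$. Let $K=\Frac(\ker D)$, a finite extension of $\Frac B$. Choose a homogeneous $h$ with $Dh\ne0=D^2h$, and put $T=\bar\varphi_3h/Dh$. Then
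$$R\subset K[T],\qquad \Frac R=K(T),\qquad D=\bar\varphi_3\frac{\partial}{\partial T},\qquad\omega_0=\omega_B\wedge dT.$$
The degree of $T$ is $\tau:=A-a$, and $\tau\ge d\ge2a$.

\begin{claim}\label{h0}
Some nonzero homogeneous $h_0\in R$ satisfies $\deg h_0<A\deg_Th_0$.
\end{claim}

\begin{proof}[Proof of the Claim]
Write $K=K_0(\zeta)$, where $K_0$ is the subfield of degree zero and $\zeta$ is homogeneous. Let $\eta$ be the valuation that is trivial on $K_0$ and monomial in $\zeta,T$, with $\eta(\zeta)=\deg\zeta$ and $\eta(T)=-a$. For homogeneous $h\in K[T]$ we have $\eta(h)=\deg h-A\deg_Th$.

Take a nonconstant $\pi\in K_0$. Then $\omega_0=\rho T\,\dlog\pi\wedge\dlog\zeta\wedge\dlog T$, with $\rho\in K$ homogeneous of degree $a$. So $\eta$ has log discrepancy $\eta(\rho T)=0$. As $\Spec R$ is klt, $\eta$ cannot be nonnegative on $R$.
\end{proof}

Let $\fq\subset B$ be zero or a homogeneous prime of height one. Consider the elements $u\in\cO$ with $\ini_wu=\varphi\psi$ and $\bar\psi\notin\fq$. For such $u$ we have $v(\partial u)=w(u)-w_3$, so
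$$0<v(u)-w(u)\le A-|w|.$$
Choose $u=u_\fq$ for which $v(u)-w(u)$ is maximal. Then
\begin{equation}\label{u}
\bar u\notin B_\fq,\qquad D\bar u\in\{0,\ \bar\varphi_3\bar\psi\}.
\end{equation}
The second assertion follows from the definition of $D$. For the first, suppose that $\bar u=\bar b/\bar g$, with $b,g\in\Lambda$ homogeneous and $\bar g\notin\fq$. Then $g(x)u-b(x)$ has $w$-initial form $\varphi\psi g$ and a larger value of $v-w$, a contradiction.

\begin{claim}\label{degree}
We have $K=\Frac B$ and $a>0$. Every nonzero homogeneous $h\in R$ satisfies $\deg h\ge\tau\deg_Th$.
\end{claim}

\begin{proof}[Proof of the Claim]
Take $u=u_{(0)}$ and put $\epsilon=v(u)-w(u)$. Let $\cO'$ be the localization of $\cO$ at the elements whose $w$-initial form is prime to $\varphi$. On $\cO'$ we have $v\ge w$. Units of $\cO'$ satisfy $v=w$, and their $v$-initial forms lie in $\Frac B$.

Write $h=\bar f$, and let $\varphi^j$ be the exact power of $\varphi$ dividing $\ini_wf$. Subtracting $w$-initial terms repeatedly gives a finite expansion
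$$f=\sum_{i\in I}g_iu^i+f',\qquad w(f')>w(f)+j\epsilon.$$
Here the $g_i$ are units of $\cO'$, and $g_ju^j$ is the only term of $w$-value $w(f)$. Let $N=\min_iv(g_iu^i)\le w(f)+j\epsilon$. Let $F(U)=\sum\bar g_iU^i$, summed over the indices that attain $N$. Since $v(g_iu^i)=w(g_iu^i)+i\epsilon$, we have $\deg F\le j$.

Let $l\ge0$ be the multiplicity of $\bar u$ as a root of $F$, and expand $\partial^lf$ by the Leibniz rule. The derivation $\partial$ lowers $w$ by at most $w_3$. So a term of $\partial^l(g_iu^i)$ in which exactly $l'$ of the factors $u$ are differentiated has $v$-value at least $v(g_iu^i)-lw_3-l'\epsilon$. Also $v(\partial^lf')>N-lw_3$. Hence
\begin{equation}\label{leibniz}
\overline{\partial^lf}=F^{(l)}(\bar u)\,(\bar\varphi_3\bar\psi)^l.
\end{equation}

Put $k=\deg_Th$. For $i\le k$, the initial form of $\partial^if$ is $D^ih$. In particular,
\begin{equation}\label{bound}
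\deg h=v(\partial^kf)+k(A-w_1-w_2)\ge w(f)+k(A-|w|)\ge jd+k(\tau-d).
\end{equation}

Suppose that $D\bar u=0$. By \eqref{u}, $\bar u\in K$ has degree at least two over $\Frac B$, so $l\le j/2$. The right side of \eqref{leibniz} lies in $K$, so $k\le l$. Then \eqref{bound} gives $\deg h\ge k(\tau+d)\ge kA$ for every $h$, contrary to Claim \ref{h0}.

Thus $\deg_T\bar u=1$, so $l=0$ and $h=F(\bar u)$. This shows that $\Frac R=(\Frac B)(\bar u)$, and hence $K=\Frac B$. It also shows that $k\le j$, so \eqref{bound} gives $\deg h\ge k\tau$. Applying this to $h_0$ gives $\tau<A$, that is, $a>0$.
\end{proof}

\noindent
\textbf{Step 3: the fibres of the ruling.}
Since $a>0$, the curve $C=\Proj B$ is $\bP^1$. Divide all degrees by $\gcd(w_1,w_2,w_3)$, so that $K=\bC(C)(\zeta)$ with $\deg\zeta=1$. The numbers $w_i$, $d$ and $a$ remain integers, while $A$ and $\tau$ may become fractions.

An \emph{invariant valuation of $K$ over $\xi\in C$} is a $\bC^*$-invariant valuation of the form
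$$f\zeta^k\mapsto e(\ord_\xi f+kl),\qquad f\in\bC(C),$$
with $e>0$ and $l\in\bQ$. We call $e$ its \emph{index} and $l$ its \emph{slope}. The prime $\fq_\xi\subset B$ gives such a valuation, of slope $l^B_\xi$. The $\bQ$-divisor $L_B=\sum l^B_\xi\,\xi$ is the Demazure divisor of $B$, so $\deg L_B>0$. An invariant valuation over $\xi$ that is nonnegative on $B$ has slope at least $l_\xi^B$. If its slope is larger, then it is positive on $B_{>0}$.

Write $\omega_B=\zeta^a\theta\wedge\dlog\zeta$, with $\theta$ a rational $1$-form on $C$. Choose a coordinate $\pi_\xi$ on $C$ vanishing at $\xi$, and define $\rho_\xi\in K$ by $\omega_B=\rho_\xi\dlog\pi_\xi\wedge\dlog\zeta$. An invariant valuation over $\xi$ takes the value
\begin{equation}\label{rho}
e(\ord_\xi\theta+1+al)
\end{equation}
on $\rho_\xi$. Since $\omega_B$ is a generator, $\ord_{\fq_\xi}\rho_\xi=1$.

The function $\pi_\xi$ has a zero on $\Spec R$, because $1/\pi_\xi\notin R_0$. Each of its finitely many zero divisors is invariant and induces an invariant valuation of $K$ over $\xi$. Choose one of least slope. Let $\nu_\xi$ be the order along it, $e_\xi$ the index, $l_\xi$ the slope, and $\delta_\xi$ the denominator of $l_\xi$. Then $\delta_\xi$ divides $e_\xi$. If $l_\xi>l_\xi^B$, the divisor lies in $\{\bar x_1=0\}$, so this happens for only finitely many $\xi$.

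\begin{claim}\label{local}
There is $\sigma_\xi\in K$, zero or homogeneous of degree $\tau$, with the following properties. Put $z_\xi=\rho_\xi(T-\sigma_\xi)$ and $\kappa_\xi=(1-\nu_\xi(z_\xi))/2$. Then $\kappa_\xi\ge0$, and every nonzero $h=\sum b_kz_\xi^k\in K[T]$ satisfies
\begin{equation}\label{gauss}
\nu_\xi(h)\le\min_k\nu_\xi(b_kz_\xi^k)+\kappa_\xi\deg_Th.
\end{equation}
If $l_\xi=l_\xi^B$, then $\kappa_\xi=0$ and $\nu_\xi|_K=\ord_{\fq_\xi}$. We can take $\sigma_\xi=0$ for almost all $\xi$.
\end{claim}

\begin{proof}[Proof of the Claim]
Drop the index $\xi$ and extend $\nu$ to $\overline K(T)$. For any $\sigma\in\overline K$ and $z=\rho(T-\sigma)$, we have $\omega_0=z\,\dlog\pi\wedge\dlog\zeta\wedge\dlog z$. Since $\nu$ has log discrepancy $1$, it follows that $\nu(z)\le1$.

Choose $\sigma\in K$, zero or homogeneous of degree $\tau$, so that $\nu(z)$ is maximal. Call $\alpha\in\overline K$ \emph{close} if $\nu(z-\alpha)>\nu(z)$. No element of $K$ is close. Indeed, suppose that $\alpha_1/\alpha_2$ is close, with $\alpha_i\in\bC(C)[\zeta^{\pm1}]$. Take a homogeneous component $\alpha_2'$ of $\alpha_2$ of least value, and the component $\alpha_1'$ of $\alpha_1$ of degree $\deg(\alpha_2'z)$. As $\nu$ is invariant, $\alpha_1'/\alpha_2'$ is close, contrary to the choice of $\sigma$.

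Both sides of \eqref{gauss} are additive in products. So it suffices to treat a polynomial $h$ that is irreducible over the henselization $K^h$. The difference $\nu(h)-\min_k\nu(b_kz^k)$ is the sum of $\nu(z-\alpha)-\nu(z)$ over the close roots $\alpha$ of $h$. Each summand is at most $1-\nu(z)=2\kappa$.

The close roots, if there are any, form one class of the relation $\nu(\alpha-\alpha')>\nu(z)$. The Galois group permutes these classes transitively. If all roots were close, their mean would be a close element of $K^h$. This is impossible, because $K$ is dense in $K^h$. So at most half of the roots are close, which proves \eqref{gauss}.

Suppose that $l=l^B$. Then $\nu|_K=r\ord_\fq$ for a positive integer $r$. For $u=u_\fq$ we have $\nu(\bar u)\ge0$, so \eqref{u} shows that $\bar u\notin K$. Hence $\bar u=\bar\psi(T-\sigma')$ with $\sigma'\in K$. Now $1\ge\nu(\rho(T-\sigma'))=r+\nu(\bar u)$, which forces $r=1$ and $\kappa=0$.

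Finally, $\nu_\xi(\rho_\xi)=1$ and $\nu_\xi(T)=0$ for almost all $\xi$. For these we take $\sigma_\xi=0$.
\end{proof}

The following inequality will be used twice. Put $k_0=\deg_Th_0$, and let $c_\xi$ be the leading coefficient of $h_0$ as a polynomial in $z_\xi$.

\begin{claim}\label{fano}
For each $\xi$, let $\mu_\xi$ be an invariant valuation of $K$ over $\xi$, of index $e'_\xi$ and slope $l'_\xi\ge l_\xi^B$. Let $\gamma_\xi\in\bQ$ satisfy $\mu_\xi(c_\xi)+k_0\gamma_\xi\ge0$. Assume that $e'_\xi=\gamma_\xi=1$ and $l'_\xi=0$ for almost all $\xi$. Then
$$\sum_\xi(1-\gamma_\xi/e'_\xi)<2.$$
\end{claim}

\begin{proof}[Proof of the Claim]
Let $f\zeta^nT^{k_0}$ be the leading term of $h_0$. Then $n<k_0a$ by Claim \ref{h0}, and $c_\xi=f\zeta^n\rho_\xi^{-k_0}$. By \eqref{rho}, the hypothesis reads
$$k_0(1-\gamma_\xi/e'_\xi)\le\ord_\xi f-k_0\ord_\xi\theta+(n-k_0a)l'_\xi.$$
Sum over $\xi$, using $\sum\ord_\xi f=0$, $\sum\ord_\xi\theta=-2$ and $\sum l'_\xi>0$.
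\end{proof}

\begin{claim}\label{delta}
If $\kappa_\xi>0$, then $\delta_\xi>d$.
\end{claim}

\begin{proof}[Proof of the Claim]
By \eqref{gauss}, Claim \ref{fano} applies to the valuations $\nu_{\xi'}|_K$ with $\gamma_{\xi'}=1-\kappa_{\xi'}$. Since $\kappa_\xi\ge\frac12$, it gives
$$\sum_{\xi'\ne\xi}\Bigl(1-\frac1{\delta_{\xi'}}\Bigr)<1+\frac1{2\delta_\xi}.$$
By Claim \ref{local}, $l_\xi>l_\xi^B$. Some $\bar x_i$ lies outside $\fq_\xi$, so the denominator of $l_\xi^B$ divides $w_i<d$. Hence $L=\sum l_{\xi'}\,\xi'$ satisfies
$$\deg L>l_\xi-l_\xi^B>\frac1{d\,\delta_\xi}.$$

Suppose that $\delta_\xi\le d$, and choose a multiple $k$ of $\delta_\xi$ in $(d/2,d]$. Then
$$\deg\lfloor kL\rfloor\ge k\deg L-\sum_{\xi'\ne\xi}\Bigl(1-\frac1{\delta_{\xi'}}\Bigr)>-1.$$
So $\lfloor kL\rfloor$ is base point free on $\bP^1$, and it has a section $f$ with $\nu_\xi(f\zeta^k)=0$.

The homogeneous function $f\zeta^k$ can have poles on $\Spec R$ only along invariant divisors. It has none along those lying over points of $C$, because the slopes were chosen minimal. Any other invariant divisor has valuation trivial on $\bC(C)$, and so nonnegative on $\zeta$, since $\bar x_1\in\bC(C)\zeta^{w_1}$. Thus $f\zeta^k\in R_k$. But $R_k=B_k$ by Claim \ref{B}, and $\nu_\xi$ is positive on $B_{>0}$, a contradiction.
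\end{proof}

\noindent
\textbf{Step 4: auxiliary weights.}

\begin{claim}\label{Q}
For each $\xi$ there is an integer-valued invariant valuation $Q_\xi$ of $K$ over $\xi$ whose Gauss extension with $Q_\xi(z_\xi)=1$ is nonnegative on $R$. For almost all $\xi$ this extension is $\nu_\xi$.
\end{claim}

\begin{proof}[Proof of the Claim]
Drop the index $\xi$. If $\kappa=0$, then $Q=\nu$ works by \eqref{gauss}. Otherwise $\kappa\ge\frac12$ and $\delta>d\ge2a$, so $\kappa\delta/a>1$. Put
$$y=\begin{cases}\lfloor\kappa\delta/a\rfloor&\text{if }\kappa<2,\\ \lceil\kappa\delta/a\rceil&\text{if }\kappa\ge2,\end{cases}\qquad Y=\frac{ya}\delta.$$
Then $Y\ge\kappa/2$ and $(\kappa-2)(Y-\kappa)\ge0$.

For $\beta>0$, define an invariant valuation over $\xi$ by
$$Q(b)=\beta\nu(b)+\frac y\delta\deg b\qquad(b\in K\text{ homogeneous}).$$
The group of Laurent monomials in $\pi,\zeta$ has a basis $t,x$ with $\nu(t)=0$, $\deg t=\delta$ and $\nu(x)\ge1$. We have $Q(t)=y\in\bZ$. Every half-open interval of length one contains a $\beta$ with $Q(x)\in\bZ$, and then $Q$ is integer-valued. Choose such a $\beta$ in $(0,1]$ if $\kappa\le1$, and in $(2Y/\kappa-1,\,2Y/\kappa]$ if $\kappa>1$. Then $\beta>0$, and
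\begin{equation}\label{two}
\beta\kappa/2\le Y\le1+\beta(\kappa-1).
\end{equation}
The first inequality is clear. For $\kappa\le1$, the second follows from $Y\le\kappa$ and $\beta\le1$. For $\kappa>1$, it follows from
$$1+\Bigl(\frac{2Y}\kappa-1\Bigr)(\kappa-1)-Y=\frac{(\kappa-2)(Y-\kappa)}\kappa\ge0.$$

Let $bz^k$ be a nonzero term of a homogeneous $h\in R$, and put $n=\deg h-k\tau$. Then $n\ge0$ by Claim \ref{degree}, and $\deg b=n-ka$ because $\deg z=A$. By \eqref{gauss} and Claim \ref{degree},
$$\nu(b)\ge-k(1-2\kappa)-\frac{\kappa\deg h}\tau=k(\kappa-1)-\frac{\kappa n}\tau.$$
Therefore
$$Q(b)+k\ge n\Bigl(\frac Ya-\frac{\beta\kappa}\tau\Bigr)+k\bigl(1+\beta(\kappa-1)-Y\bigr).$$
The right side is nonnegative by \eqref{two} and $\tau\ge2a$.
\end{proof}

\noindent
\textbf{Step 5: construction of the cover.}
Let $e'_\xi$ and $l'_\xi\ge l^B_\xi$ be the index and slope of $Q_\xi$. Claim \ref{fano} with all $\gamma_\xi=1$ gives $\sum(1-1/e'_\xi)<2$. So at most three of the integers $e'_\xi$ exceed $1$. If there are three, they form a Platonic triple.

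We choose a positively graded ring $\bC[s_1,s_2]$, polynomials $U,V$ of degree $1$ in it, and an identification $\bC(C)=\bC(U/V)$, as follows.
\begin{itemize}
\item If at most two indices exceed $1$, place the corresponding points at $0,\infty$, and take $U=s_1^{e'_0}$ and $V=s_2^{e'_\infty}$.
\item Otherwise, let $U,V$ be binary forms defining the polyhedral Galois cover $\bP^1\to C$ with ramification indices $e'_\xi$.
\end{itemize}
In both cases, the member of the pencil $\langle U,V\rangle$ over $\xi$ is $y_\xi^{e'_\xi}$ with $y_\xi$ squarefree. Every irreducible homogeneous polynomial divides exactly one $y_\xi$.

Send $\zeta$ to the finite product $\prod y_\xi^{Q_\xi(\zeta)}$, which has degree $\sum l'_\xi>0$. After rescaling the degrees of $s_1,s_2$, this gives a graded inclusion $K\subset\bC(s_1,s_2)$. For every component $\Gamma$ of $\{y_\xi=0\}$, we have $\ord_\Gamma|_K=Q_\xi$.

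Write $\omega_B=J\,ds_1\wedge ds_2$. The form $\dlog\pi_\xi\wedge\dlog\zeta$ has a simple pole along $\Gamma$, so
$$\ord_\Gamma J=Q_\xi(\rho_\xi)-1.$$
By \eqref{rho}, $Q_\xi(\rho_\xi)>0$, since $l'_\xi\ge l^B_\xi$, $a>0$ and $\ord_{\fq_\xi}\rho_\xi=1$. Thus $J$ is a homogeneous polynomial, and $\deg(JT)>0$.

The curves $\Gamma$ are disjoint in $\bC^2\setminus\{0\}$, and almost all $\sigma_\xi$ vanish. The polar parts of the functions $J\sigma_\xi$ along the components of $\{y_\xi=0\}$ therefore define a Cousin problem on $\bC^2\setminus\{0\}$. It is homogeneous of degree $\deg(JT)$. Since $H^1(\bC^2\setminus\{0\},\cO)$ lives in negative degrees, it has a homogeneous solution $\sigma\in\bC(s_1,s_2)$. That is, $\sigma-J\sigma_\xi$ is regular along every component of $\{y_\xi=0\}$, for every $\xi$.

Put $s_3=JT-\sigma$. Then $\deg s_3>0$ and $\omega_0=ds_1\wedge ds_2\wedge ds_3$. Moreover,
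$$z_\xi=\frac{\rho_\xi}J\,(s_3+\sigma-J\sigma_\xi),\qquad\ord_\Gamma\frac{\rho_\xi}J=1.$$
Expand a homogeneous $h\in R$ in powers of $s_3$. By Claim \ref{Q}, its coefficients have no pole along any $\Gamma$. Being homogeneous, they have no other poles. Hence $h\in\bC[s_1,s_2,s_3]$, and Proposition \ref{cover} is proved.
\end{proof}

\begin{thm}\label{smooth}
Let $c=p/q$ be a positive fraction in lowest terms. The following are equivalent.
\begin{enumerate}
\item $c$ is the log canonical threshold of an ideal on a smooth threefold.
\item $\one\in c\,\Pi_q(w)$ for some $w\in\bZ_{\ge0}^3$ with $|w|=p$.
\item $c\in\cM$.
\end{enumerate}
In particular, $\Tlc_{3,\mathrm{sm}}=\cM\cap(0,1]$, and every element of this set is the threshold of a polynomial with at most three terms.
\end{thm}

\begin{proof}
Assume (1). After cutting by general hyperplanes, we obtain an lc pair $(X,\fa^c)$ with a zero-dimensional lc centre, where $X$ is smooth of dimension $n\le3$. Lemma \ref{degen} gives a $c$-cone $R$. If $n\le2$, then (2) follows from Lemma \ref{terminal}.

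If $n=3$, Proposition \ref{cover} gives a generically finite morphism $\bC^3\to\Spec R$ that respects the volume forms. A divisorial valuation centred on $\bC^3$ restricts to one centred on $\Spec R$ with the same log discrepancy. So $(\bC^3,(R_m)^c)$ is lc. After clearing denominators in the degrees, $\bC[s_1,s_2,s_3]$ is a $c$-cone, and (2) again follows from Lemma \ref{terminal}.

Assume (2). By Carath\'eodory's theorem, $\one=\sum_{j=1}^r\lambda_jm_j$, where $\lambda_j>0$ and the $m_j$ are linearly independent exponents of degree $q$. Taking degrees gives $\sum\lambda_j=c$. The linear system $u\cdot m_j=1$, for $1\le j\le r$, has the nonnegative solution $w/q$. It therefore has a basic nonnegative solution, supported on $r$ coordinates on which the columns $m_j$ form an invertible matrix $M$. The row sums of $M^{-1}$ are the $\lambda_j$, and its column sums are the entries of this solution. So (3) holds.

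Assume (3), and let $\fa$ be generated by the monomials whose exponents are the columns of $M$. Put $\lambda=M^{-1}\one$ and $u=(M^{-1})^{\mathsf T}\one$. Both vectors are nonnegative with sum $c$. The relation $M\lambda=\one$ gives $\lct(\fa)\ge c$ by Howald's theorem. The monomial valuation $u$ gives $\lct(\fa)\le c$. So (1) holds.

Finally, a general linear combination of these monomials has threshold $\min\{1,c\}$. This gives the last assertion.
\end{proof}

\section{Classification of $\Tlc_3$}

We first reduce to cones, and then bound the degree $d$ in case (b) of Lemma \ref{terminal}. The reduction to klt varieties in the next lemma is known (see \cite{Pro02}); we include the argument.

\begin{lem}\label{reduce}
For every $c\in\Tlc_3$ there is a $c$-cone of dimension at most three.
\end{lem}

\begin{proof}
Let $c=\lct(X,S)$, and let $g\colon(Y,\Gamma)\to X$ be a $\bQ$-factorial dlt modification. Since $c>0$, the divisor $S_Y=g^*S$ contains no stratum of $\Gamma$. In particular, it is integral. Choose a closed point $y\in S_Y$ at which the threshold of $S_Y$ with respect to $(Y,\Gamma)$ is $c$.

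Take a local finite cover, \'etale in codimension one, on which $K_Y$, $S_Y$ and the components of $\Gamma$ are Cartier. This preserves the dlt property and the threshold. A component of $\Gamma$ through $y$ is then normal, Gorenstein and canonical, and it inherits a dlt pair of the same kind. By inversion of adjunction \cite{Kaw}, restricting to it preserves the threshold at $y$.

Repeating this removes the boundary. We obtain a Gorenstein canonical variety of dimension at most three with a Cartier divisor of threshold $c$. General hyperplane sections reduce an lc centre to a point, and Lemma \ref{degen} applies.
\end{proof}

In the next two propositions, $f$, $w$ and $d$ are as in Lemma \ref{terminal}(b), and $c\le1$. We write
\begin{equation}\label{mink}
\one=\pi+c\pi',\qquad\pi\in\Pi(f),\quad\pi'\in\Pi_q(w).
\end{equation}
If $w_i>q$, then $\pi'_i=0$ and so $\pi_i=1$.

\begin{prop}\label{cA}
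If $f$ is of type $cA$, then $c\in\cM$ or $d\le2q$.
\end{prop}

\begin{proof}
In suitable homogeneous coordinates, $f=x_1x_2+h(x_3,x_4)$. Thus $d=w_1+w_2$ and $p=w_3+w_4$. If $d>2q$, we may assume that $w_1>q$. Then $\pi_1=1$ forces $\pi=(1,1,0,0)$, so $c\pi'=(0,0,1,1)$. The weights $(w_3,w_4,0)$ satisfy condition (2) of Theorem \ref{smooth}.
\end{proof}

\begin{prop}\label{cDE}
If $f$ is of type $cD$ or $cE$, then $c\in\cM$ or $d\le30q$.
\end{prop}

\begin{proof}
In suitable homogeneous coordinates, $f=x_1^2+h(x_2,x_3,x_4)$, where $h$ has multiplicity three and $w_2\ge w_3\ge w_4$. In particular, $d\le3w_2$.

\noindent\textbf{Case 1: $d=3w_2$.}
Here $p=w_3+w_4-d/6$. We show that $w_3\ge d/5$, which gives $d<30p\le30q$. This is clear if $w_3=w_2$. Otherwise the cubic part of $h$ is a multiple of $x_2^3$, so $f$ is of type $cE$. Then $h$ contains either $x_2$ times a cubic monomial in $x_3,x_4$, or a monomial in $x_3,x_4$ of ordinary degree at most five. Hence $w_3\ge2d/9$ or $w_3\ge d/5$.

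\noindent\textbf{Case 2: $d<3w_2$.}
We may assume that $w_2>q$, since otherwise $d<3q$. No term of $h$ is divisible by $x_2^3$. As $f$ is not singular along the $x_2$-axis, $h$ contains $x_2^2x_i$, where $\{i,j\}=\{3,4\}$. Take the coefficient of $x_2^2$ in $h$ as the new coordinate $x_i$.

Now $w_1=w_2+w_i/2>q$, so $\pi_1=\pi_2=1$ in \eqref{mink}. This forces $\pi$ to be the midpoint of the exponents of $x_1^2$ and $x_2^2x_i$. Thus $c\pi'_i=\frac12$ and $c\pi'_j=1$. Moreover, $w_i$ is even and $p=w_i/2+w_j$. Substituting $x_i=s^2$ shows that the weights $(w_i/2,w_j,0)$ satisfy condition (2) of Theorem \ref{smooth}.
\end{proof}

\begin{thm}\label{all}
A fraction $c=p/q\in(0,1]$ in lowest terms lies in $\Tlc_3$ if and only if either $c\in\cM$, or there are $w\in\bZ_{>0}^4$ and a positive integer $d\le30q$ such that
$$|w|=p+d,\qquad \one\in\Pi_d(w)+c\,\Pi_q(w),$$
and the general polynomial of $w$-degree $d$ has an isolated singularity. Every element of $\Tlc_3\setminus\cM$ is attained on a weighted homogeneous isolated cDV point.
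\end{thm}

\begin{proof}
Let $c\in\Tlc_3\setminus\cM$. By Lemma \ref{reduce} and Theorem \ref{smooth}, case (b) of Lemma \ref{terminal} holds. Propositions \ref{cA} and \ref{cDE} give $d\le30q$. Since $f$ defines an isolated cDV point, so does the general polynomial of degree $d$. As $\Pi(f)\subset\Pi_d(w)$, the stated conditions hold.

Conversely, $\cM\cap(0,1]\subset\Tlc_3$ by Theorem \ref{smooth}. Let $w$ and $d$ satisfy the conditions. By \eqref{howald}, the pair $(\bC^4,I_d(w)I_q(w)^c)$ is lc. Take general $f$ and $g$ of degrees $d$ and $q$, and put $V=\{f=0\}$. As $c\le1$, Bertini's theorem shows that $(\bC^4,V+c\operatorname{div}g)$ is lc. The threefold $V$ is normal, so $(V,c\operatorname{div}g|_V)$ is lc by adjunction. The valuation defined by the grading of $V$ has log discrepancy $|w|-d=p$ and takes the value $q$ on $g$. Hence $\lct(V,\operatorname{div}g|_V)=c$. This also proves the last assertion.
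\end{proof}

\begin{rem}\label{example}\upshape
We illustrate both tests with $c=\frac{10}{11}$. Take $w=(1,11,4,6)$, $d=12$ and $f=x_1x_2+x_3^3+x_4^2$. The identity
$$\one=\tfrac16(1,1,0,0)+\tfrac13(0,0,3,0)+\tfrac12(0,0,0,2)+\tfrac56(0,1,0,0)+\tfrac5{66}(11,0,0,0),$$
together with $\frac56+\frac5{66}=\frac{10}{11}$, shows that $c\in\Tlc_3$.

For the smooth test we would need $\frac{11}{10}\one\in\Pi_{11}(w)$ with $|w|=10$. Each variable must then occur with exponent at least $2$ in some monomial of degree $11$, so all $w_i\le5$. Up to order, five cases remain.
\begin{itemize}
\item For $(0,5,5)$ and $(2,4,4)$, there is no monomial of degree $11$.
\item For $(2,3,5)$, the last exponent is at most $1$.
\item For $(3,3,4)$, the last exponent is always $2$.
\item For $(1,4,5)$, the last two exponents have sum at most $2$.
\end{itemize}
Hence $\frac{10}{11}\notin\Tlc_{3,\mathrm{sm}}$.
\end{rem}

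\end{document}
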